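# The Coulomb threshold for the absolutely continuous spectrum of multidimensional Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $-\Delta+V$ on $\mathbb R^d$ has purely absolutely continuous positive spectrum whenever $V$ is bounded and $V=o(1/|x|)$, with no assumption on derivatives. For $d\ge4$ this is sharp up to a logarithmic factor: a generic potential of size $o(|x|^{-1}\log^{60}|x|)$ has no absolutely continuous spectrum. The same construction gives the exponents $3/4$ for $d=3$ and $2/3$ for $d=2$. This disproves the Kiselev–Last conjecture in every dimension $d\ge2$.

## 1. Introduction

Let $H_V=-\Delta+V$ on $L^2(\mathbb R^d)$, with $V$ real and bounded. How fast must $V$ decay for the absolutely continuous (a.c.) spectrum to survive?

**Known results.** If $V=O(|x|^{-1-\epsilon})$, the positive spectrum is purely a.c. [1]. For $d=1$, the a.c. spectrum survives when $V=O(|x|^{-1/2-\epsilon})$ [4, 16], and even when $V\in L^2$ [6]. It is pure when $V=o(1/|x|)$ [16].

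Kiselev and Last [11, Conjecture I] conjectured that $V=O(|x|^{-1/2-\epsilon})$ implies $\sigma_{ac}(H_V)=[0,\infty)$ in every dimension. For $d\ge2$, the known results of this kind need further hypotheses, for example:

- oscillation of $V$ [7, 13];
- angular regularity of $V$ [15];
- convergence of $\sum|\lambda_j|^{1/2}$ over the negative eigenvalues of both $H_V$ and $H_{-V}$ (Safronov [17]).

Under a size condition alone, Denisov obtained a.c. spectrum for almost every coupling constant when $d=3$ and $\int r\sup_{|x|=r}|V|^2\,dr<\infty$. His survey [8] states this result and records that nothing was known for decay exponents slightly below $1$.

Becker and Yang [3] recently disproved Simon's stronger conjecture, in which $V$ is small only in a mean square sense. For $\sigma<1/3$ they construct $V\ge0$ with $\int|x|^{1-d+\sigma}V^2<\infty$ and pure point spectrum. Their potentials contain barriers whose heights are only uniformly bounded, so they do not decide the pointwise question.

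**New results.** Put
$$\alpha_2=\tfrac23,\qquad \alpha_3=\tfrac34,\qquad \alpha_d=1\ \ (d\ge4),\qquad v(x)=\frac{\log^{60}(2+|x|)}{(2+|x|)^{\alpha_d}} .$$
Let $X$ be the Banach space of real continuous $V$ with $V/v\to0$ at infinity, normed by $\sup|V|/v$.

**Theorem A.** *Let $d\ge2$. For all $V$ in a dense $G_\delta$ subset of $X$, the spectrum of $H_V$ in $(0,\infty)$ is purely singular continuous. There are $C^\infty$ potentials of arbitrarily small norm in $X$ with this property.*

**Theorem B.** *Let $d\ge2$. There is a constant $C_d$ such that, if $V$ is real and bounded and $A=\limsup_{|x|\to\infty}|x||V(x)|<\infty$, then $H_V$ is purely absolutely continuous on $(C_dA^2,\infty)$. In particular, if $V=o(1/|x|)$, it is purely absolutely continuous on $(0,\infty)$.*

In both theorems the essential spectrum is $[0,\infty)$. They have the following consequences.

1. The Kiselev–Last conjecture is false for every $d\ge2$.
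2. For $d\ge4$, the bound $V=O(|x|^{-\alpha})$ guarantees the presence of a.c. spectrum **if and only if $\alpha\ge1$**.
3. For $d\ge4$, the condition $\int|x|^{1-d+\sigma}V^2<\infty$ does not guarantee a.c. spectrum for any $0\le\sigma<1$. For $\sigma>1$ the wave operators exist [12].

We do not determine the critical exponent for $d=2,3$; it lies in $[\alpha_d,1]$. The power $60$ is not optimized.

**Ideas.** A weak periodic potential reflects only a narrow range of energies. In several dimensions, different energies can be sent to different places and reflected there simultaneously, at no cost in the supremum norm. The task is to sort the energies using a potential of nearly Coulomb size.

We sort by repeated subdivision. Each step temporarily gives the wave a large angular momentum, which makes its phase sensitive to the energy. The transfer uses adiabatic passage, a device from magnetic resonance and optics. As the energy band narrows, larger angular momenta become usable, so the resolution grows geometrically.

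Focusing, periodic reflectors and compactly supported approximate solutions also appear in [3]. The new ingredient is the sorting. The category argument follows Simon [18].

Theorem B is proved in Section 8, independently of the rest. It uses the wave equation, with a multiplier of Dafermos–Rodnianski type [5] and Alinhac's ghost weight [2]. These two tools were combined for nonlinear waves in [14].

## 2. Reduction and averaging over the energy

For $H=H_V$ and $k,\eta>0$, define the seminorm
$$[g]_k=\sqrt\eta\,\|(H-k^2-i\eta)^{-1}g\| .$$
The spectral theorem and the reality of $V$ give
$$\int_0^\infty[g]_k^2\,2k\,dk\le\pi\|g\|^2,\qquad [\bar g]_k=[g]_k,\qquad [(H-k^2)u]_k\le\sqrt\eta\,\|u\|. \tag{1}$$
As $\eta\to0$, we have $[g]_k^2\to\pi\mu_g'(k^2)$ for a.e. $k$, where $\mu_g$ is the spectral measure of $g$.

Fix $I=[k_0,k_1]$ with $0<k_0<k_1\le1.1k_0$. Constants denoted $C_I$ depend only on $I$.

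**Proposition 1.** *Let $V_0,f\in C_c^\infty$ be real and let $0<\delta<1$. For every sufficiently large $R$ there is a real $W\in C_c^\infty(\{|x|>R\})$ with $\|W\|_X<\delta$ such that, for $H=H_{V_0+W}$,*
$$\lim_{\eta\to0}\int_I\min(1,[f]_k)\,dk\le C_I\sqrt\delta .$$

*Proof of Theorem A from Proposition 1.* The function $\Phi_\eta(V)=\int_I\min(1,[f]_k)\,dk$ is continuous on $X$. Hence
$$\{V:\ \Phi_\eta(V)<1/j\text{ for some }\eta<1/j\}$$
is open, and it is dense by the proposition. On the intersection over $j$, we have $\mu_f'(k^2)=0$ for a.e. $k\in I$. Intersecting over countably many $I$ and a countable total set of $f$ eliminates the a.c. spectrum.

For $\phi\in C_c(0,\infty)$, the quantity $T^{-1}\int_0^T|\langle e^{-itH}\phi(H)f,\phi(H)f\rangle|^2dt$ is also continuous in $V$. By Wiener's theorem, it tends to the sum of the squared atoms of $\mu_{\phi(H)f}$ as $T\to\infty$. This limit vanishes for $V\in C_c^\infty$ [10]. So the same argument eliminates positive eigenvalues.

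Finally, $W$ vanishes on $|x|\le R$. The whole argument therefore also works in the Fréchet space $X\cap C^\infty$, topologized by the norm of $X$ and the $C^j$ norms on balls. ∎

Write $x=r\theta$ with $\theta\in S=S^{d-1}$, and set $U_k\psi=r^{-(d-1)/2}e^{ikr}\psi(r,\theta)$. Then $U_k$ is unitary from $L^2(dr\,d\theta)$ to $L^2(\mathbb R^d)$. Outside the support of $V_0$,
$$(H-k^2)U_k=U_kP_k,\qquad P_k=-2ik\partial_r-\partial_r^2+r^{-2}\Lambda+W,$$
where $\Lambda=-\Delta_S+(d-1)(d-3)/4$.

The next lemma takes the place of resolvent estimates. Its constant is independent of $H$ and $\eta$.

**Lemma 2.** *Let $K\subset I$ be an interval with $|K|\ge1/T$. Suppose that $E_k\in L^2(dr\,d\theta)$ is $C^1$ in $k\in K$, is supported in $\ell\le r\le\ell+T$, and satisfies*
$$\|E_k\|+T^{-1}\|\partial_kE_k\|\le\varepsilon T^{-1/2}.$$
*Then $\int_K[U_kE_k]_k^2\,dk\le C_I\varepsilon^2|K|$.*

*Proof.* By subdividing, assume $|K|\le2/T$. Put $g_k=e^{-ik\ell}U_kE_k$, so that $\|\partial_kg_k\|\le\varepsilon T^{1/2}$. For a fixed $k'\in K$,
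$$[g_k]_k\le[g_{k'}]_k+\int_K[\partial_\kappa g_\kappa]_k\,d\kappa .$$
By (1) and Minkowski's inequality, the $L^2(K)$ norm of the right side is at most $C_I\varepsilon T^{-1/2}$. ∎

A *layer* is a real smooth potential with compact support in a shell $\ell<r<\ell+T$. Let $F,F'$ be functions on $S$. We say that the layer *carries $F$ to $F'$ at $k$ with error $\varepsilon$* if there is a smooth $\psi$ on the shell such that:

- $\psi=F$ near $r=\ell$;
- $\psi=cF'$ near $r=\ell+T$, for a constant $c$ with $|c|=1$;
- $T^{1/2}\|P_k\psi\|+T^{-1/2}\|\partial_r\psi\|\le\varepsilon$.

**Lemma 3.** *Suppose this holds, with the same $F,F'$, for all $k$ in an interval $K\subset I$ with $|K|\ge1/T$. Then there is a family $\psi_k$, piecewise constant in $k$ and with the first two properties, such that*
$$\int_K[U_kP_k\psi_k]_k^2\,dk\le C_I\varepsilon^2|K|.$$

*Proof.* Divide $K$ into intervals of length between $1/T$ and $2/T$. On each, use the function $\psi$ belonging to one point $k'$. Apply Lemma 2 to $P_k\psi=P_{k'}\psi-2i(k-k')\partial_r\psi$. ∎

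## 3. The outgoing wave and the geometry

Sections 3–7 prove Proposition 1. Write $\alpha=\alpha_d$, and let $\nabla$ denote the gradient on $S$. Implied constants may depend on $d,I,V_0,f,\delta$. They never depend on $R$, $\eta$, $k$ or the stage of the construction.

**Coordinates.** Let $q=\max(d-2,1)$. Let $\Omega\subset S$ be the union of the $2d$ disjoint open sets $\{\pm\theta_i>|\theta_j|\text{ for all }j\ne i\}$. It has full measure.

For $d\ge3$, use on each piece, after a rotation, the coordinates $\theta=(\sin\varphi,\cos\varphi\,\omega(z))$. Here $z\in\mathbb R^q$ is a stereographic coordinate on $S^{d-2}$. These coordinates can be chosen smooth up to the boundary of the piece, and
$$|\nabla\varphi|=1,\qquad \nabla z_i\cdot\nabla z_j=\gamma\,\delta_{ij},\qquad \nabla\varphi\cdot\nabla z_i=0, \tag{2}$$
with $\gamma$ smooth and positive. For $d=2$, let $z=\varphi$ be arclength and put $\gamma=1$. Only the last identity in (2) then fails.

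**Scales.** Put $b=64^{2\alpha-1}\in\{4,8,64\}$, so that $b\le8^q$. Define
$$\lambda_n=n+\log R,\qquad h_n=8^{-n}R^{-1/2},\qquad r_n=\lambda_n^2h_n^{-2},\qquad N_n=b^n,\qquad M_n=8^{nq/2}.$$
Let $n_*$ be the first $n$ with $\lambda_n\ge R^{1/100}$. For $n\le n_*$,
$$\log r_n\asymp\lambda_n,\qquad r_{n+1}\asymp r_n,\qquad \lambda_n^{100}\lesssim R,\qquad N_n=\Big(\frac{r_n}{\lambda_n^2R}\Big)^{2\alpha-1}. \tag{3}$$
Also $\sum_n\lambda_n^{-2}\lesssim1/\log R$.

**Bands and cubes.** The *bands of generation $n$* are the $N_n$ equal subintervals of $I$. To each band $J$ assign a cube $Q_J$ of side $h_n$, as follows. Start with $Q_I=[0,h_0]^q$. Give the $b$ children of $J$ distinct cubes among the $8^q$ equal subcubes of $Q_J$. Set
$$\Omega_J=\{\theta\in\Omega:\ z(\theta)\in\operatorname{int}Q_J+h_0\mathbb Z^q\}.$$
Let $Z_J:\Omega_J\to(0,1)^q$ be the position of $z(\theta)$ in its cube, rescaled by $h_n^{-1}$. Within one generation the sets $\Omega_J$ are **disjoint**, and $|\Omega_J|\lesssim M_n^{-2}$.

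**The outgoing wave.** Write $(H_{V_0}-k^2-i0)^{-1}f=U_k\psi_k^0$. By the limiting absorption principle for compactly supported potentials, this is the free outgoing resolvent applied to a source with fixed compact support that depends smoothly on $k\in I$.

The expansion of the free Green function then gives, uniformly in $k$ and $\theta$ as $r\to\infty$,
$$\psi^0_k\to A_k(\theta),\qquad \partial_r\psi_k^0\to0,\qquad \partial_k\psi^0_k,\ \partial_k\partial_r\psi_k^0=O(1). \tag{4}$$
The amplitude $A_k(\theta)$ is continuous.

Choose real $a_k\in C_c^\infty(\Omega)$ and real $\beta_k\in C^\infty(S)$, constant in $k$ on each of $2^{j_0}$ equal subintervals of $I$, with $\|A_k-a_ke^{i\beta_k}\|_{L^2(S)}\le\delta$. Next choose $\chi\in C_c^\infty((0,1)^q;[0,1])$ equal to $1$ on so much of the cube that $\|a_k(1-\chi(Z_I))\|_{L^2(S)}\le\delta$ for all $R\ge1$. These choices are independent of $R$.

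For $k$ in a band $J$ of generation $n$, define the real profile
$$F_{n,k}=M_n\,a_k\,\chi(Z_J),$$
extended by zero outside $\Omega_J$. We shall carry $F_{n,k}$ to $F_{n+1,k}$ between the radii $r_n$ and $r_{n+1}$.

**Supports.** The set
$$D=\{(1-t)Z_*+tZ:\ Z_*\in[0,1]^q,\ Z\in\operatorname{supp}\chi,\ \tfrac18\le t\le1\}$$
is a compact subset of $(0,1)^q$. Let $D_J$ be the set of $\theta\in\Omega_J\cap\bigcup_k\operatorname{supp}a_k$ with $Z_J(\theta)\in D$. Fix $\chi_J\in C_c^\infty(\Omega_J;[0,1])$ equal to $1$ on $D_J$.

## 4. A phase mask that acts on one range of energies

Fix a band $J$ of generation $n<n_*$, and drop the index $n$ from $\lambda,h,N,M$.

Divide $J$ into $B_n$ equal *sub-bands*, where $B_n$ is a power of $2$ with $\lambda^4\le B_n<2\lambda^4$. For large $R$, each sub-band lies in one child of $J$, and $a_k,\beta_k$ are constant on it. A sub-band has the form
$$[k_c-\zeta,\ k_c+\zeta],\qquad \zeta\asymp N^{-1}\lambda^{-4}.$$
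Its *core* is the interval $|k-k_c|\le\zeta(1-\lambda^{-2})$.

Call a smooth profile $F$ supported in $D_J$, or a real smooth phase $\Psi$ on $\Omega_J$, *admissible* if it satisfies the corresponding bound
$$|\nabla^jF|\lesssim M(\lambda^2/h)^j\quad(0\le j\le2),\qquad |\nabla^j\Psi|\lesssim\lambda^2h^{-j}\quad(j=1,2).$$
For $d\ge3$ we also require
$$|\nabla\varphi\cdot\nabla F|\lesssim M\lambda^2,\qquad |\nabla\varphi\cdot\nabla\Psi|\lesssim\lambda^2 .$$
If $F$ and $\Psi$ are admissible, so is $Fe^{i\Psi}$.

Define a thickness $T$ and an angle $\vartheta$ by
$$T=\begin{cases}r_n\lambda^{-32},&d\ge3,\\ r_n\lambda^{-32}/N,&d=2,\end{cases}\qquad \vartheta^2=\frac{\lambda^{16}N}{T}.$$
By (3),
$$T\gtrsim\lambda^{68},\qquad \vartheta^2\le\lambda^{48}/R\lesssim\lambda^{-52},\qquad \vartheta^2\zeta T\asymp\lambda^{12}. \tag{5}$$
In particular, every core has length at least $1/T$.

**Lemma 4.** *Let $K$ be a sub-band of $J$, let $\Psi$ be admissible, and let $[\ell,\ell+T]\subset[r_n,r_{n+1}]$. There is a layer on this shell, with angular support in $\Omega_J$ and $|W|\lesssim\lambda^{44}r_n^{-\alpha}$, that has the following property. For every admissible $F$, and every $k$ in the core of a sub-band of $J$, it carries $F$ to*
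$$F'=\begin{cases}Fe^{i\Psi},&k\in K,\\F,&k\notin K,\end{cases}$$
*with error $O(\lambda^{-6})$. The function $\psi$ has angular support in $D_J$.*

*Proof.* **Step 1: the potential.** Choose a smooth nondecreasing function $\tau(r)$ with $\tau^{(j)}=O(T^{-j})$. Require that it equal $0$ near $\ell$, $\pi$ near $\ell+T/2$, and $2\pi$ near $\ell+T$. Let $k_c$ be the center of $K$, and set
$$m=\vartheta r_n,\qquad \kappa=k_c-\zeta\cos\tau,\qquad p(r)=\sqrt{\kappa^2-m^2/r^2}-\kappa .$$
Then $|p|\asymp\vartheta^2$, $p^{(j)}=O(\vartheta^2T^{-j})$, and
$$p^2+m^2/r^2=-2\kappa p. \tag{6}$$

Let $\Gamma=m\varphi+\int_\ell^rp$ on the first half of the shell, and $\Gamma=m\varphi+\int_\ell^rp-\Psi$ on the second half. Define
$$W=2p\,\zeta\,\sin\tau\,\cos\Gamma\;\chi_J(\theta).$$
This is smooth because $\sin\tau$ vanishes near the middle of the shell. By (5) and (3), $|W|\lesssim\lambda^{12}/T\lesssim\lambda^{44}r_n^{-\alpha}$.

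**Step 2: an isolated eigenvalue.** On $2\pi$-periodic functions of a variable $\Gamma$, consider the self-adjoint operator
$$\mathcal J(\tau)=2\kappa\,\partial_\Gamma^2-2ik\,\partial_\Gamma+2\zeta\sin\tau\cos\Gamma .$$
Its diagonal entry on $e^{ij\Gamma}$ is $2j(k-j\kappa)$. Put $\xi=(k-k_c)/\zeta$. Since $k$ lies in a core, $\big||\xi|-1\big|\ge\lambda^{-2}$.

The compression of $\mathcal J$ to the span of $1$ and $e^{i\Gamma}$ is
$$\zeta\begin{pmatrix}0&\sin\tau\\ \sin\tau&2(\xi+\cos\tau)\end{pmatrix}.$$
Its eigenvalues are at least $-k_0$, and they differ by $2\zeta|\xi+e^{i\tau}|\ge2\zeta\lambda^{-2}$. The compression to the orthogonal complement is at most $-3k_0$, because $k,\kappa\in[k_0,1.1k_0]$. The off-diagonal blocks have norm at most $\zeta$.

Apply the min–max principle with the inequality $2\zeta xy\le\zeta^2x^2/k_0+k_0y^2$. The two largest eigenvalues of $\mathcal J$ lie within $\zeta^2/k_0$ of those of the matrix, and all others are at most $-2k_0$. Since $\zeta\lesssim\lambda^{-4}$, each of the two largest is simple and is at distance at least $\zeta\lambda^{-2}$ from the rest of the spectrum.

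At $\tau=0$ these two eigenvalues are $0$ and $2\zeta(\xi+1)$. At $\tau=\pi$ they are $0$ and $2\zeta(\xi-1)$. In both cases the eigenfunctions are $1$ and $e^{i\Gamma}$, respectively. Their order is reversed exactly when $|\xi|<1$.

Let $\nu(\tau)$ be the eigenvalue branch with $\nu(0)=0$. Let $\Pi(\tau)$ be its projection and $\mathcal S(\tau)$ its reduced resolvent. Define an eigenfunction $e(\tau)$ by $e_\tau=[\Pi_\tau,\Pi]e$ and $e(0)=1$, so that $e_\tau\perp e$. By the preceding paragraph:

- $e(\pi)$ is a multiple of $e^{i\Gamma}$ if $k\in K$, and is constant otherwise;
- $\nu(2\pi)=0$, and $e(2\pi)$ is a unimodular constant.

On the circle of radius $\zeta\lambda^{-2}/2$ around $\nu$, the resolvent of $\mathcal J$ is $O(\lambda^2/\zeta)$ from $H^s$ to $H^{s+2}$, for each $s\ge0$. The $\tau$-derivatives of $\mathcal J$ are $O(\zeta)$ from $H^{s+2}$ to $H^s$. Differentiating the contour integrals for $\Pi$ and $\mathcal S$ therefore gives, in every fixed Sobolev norm,
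$$\partial_\tau^je=O(\lambda^{2j}),\qquad \partial_\tau^j\mathcal S=O(\zeta^{-1}\lambda^{2+2j}),\qquad \nu,\ \nu_\tau=O(\zeta). \tag{7}$$

**Step 3: the approximate solution.** Regard $e$ as a function of $r$, and put
$$e_1=\frac{2ik}{p}\,\mathcal S\,\partial_re,\qquad c(r,\Gamma)=\exp\Big(-\frac{i}{2k}\int_\ell^rp\nu\Big)(e+e_1).$$
By (5) and (7), $\partial_r^je_1=O(\lambda^{-8}(\lambda^2/T)^j)$. Since $p(\mathcal J-\nu)e_1=2ik\,\partial_re$, we obtain
$$|-2ikc_r+p\mathcal Jc|=2k|\partial_re_1|\lesssim\lambda^{-6}/T. \tag{8}$$
Also $\partial_r^j\partial_\Gamma^ic=O((\lambda^{12}/T)^j)$ for $i,j\le2$.

Let $\tilde F=F$ on the first half of the shell and $\tilde F=F'$ on the second half. Set $\psi=\tilde F\,c(r,\Gamma(r,\theta))$.

Where $\tau$ is constant, $e_1=0$. The description of $e(\pi)$ shows that the two formulas for $\psi$ agree near the middle of the shell. Indeed, if $k\in K$, the factor $e^{i\Psi}$ cancels the jump of $\Gamma$. If $k\notin K$, then $c$ is independent of $\Gamma$ there. The description of $e(2\pi)$ gives the required values near the outer end.

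**Step 4: the error.** Using (6),
$$\begin{aligned}P_k\psi={}&\tilde F(-2ikc_r+p\mathcal Jc)-\tilde F(c_{rr}+2pc_{r\Gamma}+p'c_\Gamma)\\&+r^{-2}\big\{c\,\Lambda\tilde F-(2\nabla\tilde F\cdot\nabla\Gamma+\tilde F\Delta_S\Gamma)c_\Gamma-\tilde F(|\nabla\Gamma|^2-m^2)c_{\Gamma\Gamma}\big\}.\end{aligned}$$
We bound each term after multiplying it by $T/M$.

- The first term is $O(\lambda^{-6})$ by (8).
- The second is $O(\lambda^{24}/T+\vartheta^2\lambda^{12})=O(\lambda^{-40})$.
- In the last line, the terms containing $m^2$ cancel because $|\nabla\varphi|=1$. The terms without $m$ give $O(\lambda^4T/r_n)$, since $h^{-2}\le r_n$.
- The terms linear in $m$ give $O(\vartheta\lambda^2T/r_n)$ if $d\ge3$. If $d=2$, they are bounded by a constant times
$$\vartheta\lambda^2Tr_n^{-1/2}=\lambda^{10}(NT/r_n)^{1/2}=\lambda^{-6}.$$

Thus $|P_k\psi|\lesssim M\lambda^{-6}/T$. Moreover, $|\partial_r\psi|\lesssim M(\vartheta^2+\lambda^{12}/T)\lesssim M\lambda^{-6}$. Since $|\Omega_J|\lesssim M^{-2}$, the lemma follows. ∎

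## 5. Sorting the energies

Keep the notation of Section 4. Let $K$ be a sub-band with center $k_c$, contained in the child $J'$ of $J$. In the variable $Z=Z_J$, the cube $Q_{J'}$ is the image of the unit cube under a homothety of ratio $1/8$ with center $Z_*\in[0,1]^q$. Put $Y=Z-Z_*$.

Consider the shell with radii $\ell_1=r_n+B_nT$ and $\ell_2=r_{n+1}-B_nT$. Its thickness is comparable to $r_n$. Let $t(r)$ be the affine function of $1/r$ with $t(\ell_1)=1$ and $t(\ell_2)=1/8$. Then $\Sigma=-h^2r^2t'(r)$ is a constant, and $\Sigma\asymp\lambda^2$. Define
$$\chi_t=t^{-q/2}\chi(Z_*+Y/t),\qquad \sigma_t=-\frac{\Sigma|Y|^2}{2\gamma t},\qquad G_t=Ma_k\chi_te^{ik_c\sigma_t}.$$
By (2), the profiles $G_t$ and the phases $k_c\sigma_t$ are admissible. Also
$$G_1=F_{n,k}e^{ik_c\sigma_1},\qquad G_{1/8}=F_{n+1,k}e^{ik_c\sigma_{1/8}} .$$

**Lemma 5.** *For $k\in K$, the zero potential on $[\ell_1,\ell_2]$ carries $G_1$ to $G_{1/8}$ with error $O(\lambda^{-2})$.*

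*Proof.* Take $\psi=G_{t(r)}$. First treat $a_k$ and $\gamma$ as constants, and put $\varkappa=\gamma/(rh)^2$. Then $\varkappa\nabla_Z\sigma_t=(t'/t)Y$. This gives the eikonal and transport equations
$$2\partial_r\sigma_t+\varkappa|\nabla_Z\sigma_t|^2=0,\qquad 2\partial_r\chi_t+\varkappa(2\nabla_Z\sigma_t\cdot\nabla_Z\chi_t+\chi_t\Delta_Z\sigma_t)=0 .$$
Consequently,
$$(-2ik_c\partial_r-\varkappa\Delta_Z)\psi=-Ma_ke^{ik_c\sigma_t}\varkappa\,\Delta_Z\chi_t=O(M\lambda^{-2}/r_n).$$

We have $\partial_r^j\psi=O(M(\lambda^2/r_n)^j)$ and $|k-k_c|\lesssim\lambda^{-4}$. So the terms $(k-k_c)\partial_r\psi$ and $\partial_r^2\psi$ satisfy the same bound. The remaining angular terms, including all derivatives of $a_k$ and $\gamma$, contain at most one factor $h^{-1}$. They are $O(M\lambda^4r_n^{-3/2})$. Hence $|P_k\psi|\lesssim M\lambda^{-2}/r_n$.

To make $\psi$ independent of $r$ near the ends, reparametrize $r$ on the two end intervals of length one, with bounded derivatives. On those intervals $|P_k\psi|\lesssim M\lambda^2/r_n$. This adds only $O(\lambda^2r_n^{-1/2})$ to the error. ∎

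**Definition of $W$ on $[r_n,r_{n+1}]$.** For each band $J$ of generation $n$, place the following layers in order.

1. On $[r_n,\ell_1]$, place $B_n$ masks from Lemma 4, one for each sub-band, with $\Psi=k_c\sigma_1$. If $n=0$, use $\Psi=k_c\sigma_1-\beta_k$ instead.
2. Leave $[\ell_1,\ell_2]$ empty.
3. On $[\ell_2,r_{n+1}]$, place $B_n$ masks, one for each sub-band, with $\Psi=-k_c\sigma_{1/8}$.

Different bands use the same radial intervals but disjoint angular sets $\Omega_J$. Therefore the total potential still satisfies
$$|W|\lesssim\lambda_n^{44}r_n^{-\alpha}\qquad(r_n\le r\le r_{n+1}). \tag{9}$$
For the same reason, the approximate solutions of one band do not meet the potentials of the others.

If $k$ lies in a core, these layers successively carry $F_{n,k}$ to $F_{n+1,k}$. For $n=0$ the initial profile is $e^{i\beta_k}F_{0,k}$. The errors in stage $n$ add up to
$$O(B_n\lambda_n^{-6}+\lambda_n^{-2})=O(\lambda_n^{-2}). \tag{10}$$

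## 6. The mirrors

Write $L=\lambda_{n_*}$, $r_*=r_{n_*}$ and $N=N_{n_*}$, and put $\epsilon=L^3(Nr_*)^{-1/2}$. By (3), for a band $J$ of the last generation,
$$\epsilon\le L^4R^{1/2}r_*^{-\alpha}\le L^{54}r_*^{-\alpha},\qquad \epsilon/|J|\lesssim L^3R^{-1/2}\to0. \tag{11}$$

**Lemma 6.** *For each such $J$ there is a real $w_J\in C_c^\infty((2,T))$, with $T\asymp r_*L^{-4}$ and $|w_J|\le\epsilon$, that has the following property. For $k\in J$ outside a set of measure $O(|J|/L)$, there is a real smooth function $y$ on $[0,\infty)$, vanishing beyond $T$, such that*
$$y(t)=\cos(kt+\omega_0)\ \text{ on }[0,2],\qquad \|y\|^2\lesssim r_*L^{-3},\qquad \|-y''+(w_J-k^2)y\|\le r_*^{-1}.$$
*Here $\omega_0$ is a real number depending on $k$.*

*Proof.* Divide $J$ into equal windows of length between $c\epsilon$ and $2c\epsilon$, where $c>0$ is a small constant. To the window with center $k_i$ assign a segment of length $L^2/\epsilon$, and put $w_J(t)=\epsilon\cos(2k_it)$ there. Place the segments one after another, with unit gaps for smooth interpolation. The total length is $T\asymp L^2|J|/\epsilon^2\asymp r_*L^{-4}$.

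Fix a window and consider $-y''+\epsilon\cos(2k_it)y=k^2y$. By variation of constants, its monodromy matrix over $[0,\pi/k_i]$, in the coordinates $(y,y'/k_i)$, is
$$-\mathrm{Id}-\frac{\pi\epsilon}{4k_i^2}\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(|k-k_i|+\epsilon^2).$$
For small $c$, the window therefore lies in a spectral gap. There is a real Floquet solution that decays at a rate at least $c'\epsilon$.

Let $\tilde w$ equal $w_J$ up to the end of the chosen segment and equal $\epsilon\cos(2k_it)$ afterwards. For $E=k^2$, let $y_E$ be the real decaying solution for $\tilde w$, normalized by
$$(y_E(0),y_E'(0))=(\sin\omega(E),\cos\omega(E)).$$
The Wronskian identity shows that $\omega$ is monotone and that $|\omega'(E)|=\|y_E\|^2$. Moreover, $\omega(E)\in\pi\mathbb Z$ exactly at the Dirichlet eigenvalues.

There are $O(\epsilon T)$ such eigenvalues in the window. To see this, add a Dirichlet condition at the start $t_i$ of the segment. This changes the count by at most one. The periodic half-line has at most one eigenvalue in a gap [9]. The eigenvalues on $[0,t_i]$ are within $\epsilon$ of $(\pi j/t_i)^2$, so they contribute $O(1+\epsilon T)$. Finally, $\epsilon T\ge1$.

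It follows that $\int\|y_E\|^2dE\lesssim\epsilon T$ over the window. Hence $\|y_E\|^2\le LT$ outside a fraction $O(1/L)$ of the window.

On the last unit interval of the segment, the $H^1$ norm of $y_E$ is $O(e^{-c''L^2}\|y_E\|)$. Cut $y_E$ off there. Since $r_*\le e^{CL}$, the residual is $o(r_*^{-1})$. Multiplication by a constant comparable to $1$ gives the stated normalization. ∎

For a shift $s\in[0,1]$, to be chosen below, complete the definition of $W$ by
$$W=\sum_Jw_J(r-r_*-s)\,\chi_J(\theta)\quad(r\ge r_*),\qquad W=0\quad(r\le r_0).$$
By (9) and (11), $\|W\|_X\lesssim(\log R)^{-6}$.

## 7. Proof of Proposition 1

Below, $o(1)$ refers to $R\to\infty$ and is uniform in $\eta$ and $s$.

**Entrance.** Let $\rho(r)$ be a smooth function equal to $0$ for $r\le r_0/2$ and to $1$ near $r_0$, obtained by rescaling a fixed function. With $F=e^{i\beta_k}F_{0,k}$, put $\psi_k=(1-\rho)\psi_k^0+\rho F$ for $r\le r_0$. On $[r_0/2,r_0]$,
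$$P_k\psi_k=\rho\, r^{-2}\Lambda F-(2ik\rho'+\rho'')(F-\psi^0_k)+2\rho'\partial_r\psi_k^0 .$$
We have $\|F-A_k\|_{L^2(S)}\le2\delta$ and $\|r^{-2}\Lambda F\|_{L^2(S)}\lesssim\lambda_0^{-2}/r_0$. By (4), Lemma 2 applies on each of the $2^{j_0}$ intervals with $\varepsilon=C_I\delta+o(1)$.

**Sorting.** Suppose $k$ lies in a core at every stage. Continue $\psi_k$ through all the layers, using the families from Lemma 3 multiplied by the accumulated unimodular constants. Near $r_*$ this gives
$$\psi_k=c(k)F_J,\qquad |c(k)|=1.$$
Here $J$ is the last band containing $k$, and $F_J=F_{n_*,k}$ is real and independent of $k\in J$.

**Reflection.** Divide each last band into intervals of length between $1/r_*$ and $2/r_*$. Discard those contained in the exceptional set of Lemma 6. In each remaining interval choose a nonexceptional point $k'$, with its $y$ and $\omega_0$.

Extend $y$ to $t<0$ as $\cos(k't+\omega_0)$. For $k$ in this interval put
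$$y_k(t)=y(t)+\rho_0(t)\big(\cos(kt+\omega_0)-\cos(k't+\omega_0)\big),$$
where $\rho_0$ is smooth, equals $1$ for $t\le1$, and vanishes for $t\ge2$. On $r\ge r_*$, the residual
$$g_k=(-\partial_r^2+r^{-2}\Lambda+W-k^2)\big(y_k(r-r_*-s)F_J\big)$$
satisfies
$$\|g_k\|+r_*^{-1}\|\partial_kg_k\|\lesssim r_*^{-1}(1+\|y\|)\lesssim r_*^{-1/2}L^{-3/2}.$$
Here we used $|k-k'|\le2/r_*$ and $\|r^{-2}\Lambda F_J\|_{L^2(S)}\lesssim1/r_*$. So Lemma 2 applies to $e^{-ikr}g_k$, with $T=r_*$ and $\varepsilon=O(L^{-3/2})$.

**Gluing.** Let $\mathcal G$ be the set of $k$ that lie in a core at every stage and have not been discarded. Then
$$|I\setminus\mathcal G|\lesssim\sum_n\lambda_n^{-2}+L^{-1}=o(1).$$
For $k\in\mathcal G$, put $\Theta(k)=\omega_0-kr_*-\arg c(k)$. This function is measurable and does not depend on $s$. Define
$$u_k=\begin{cases}\operatorname{Re}\big(e^{i(\Theta(k)-ks)}U_k\psi_k\big),&r\le r_*,\\[2pt] r^{-(d-1)/2}\,y_k(r-r_*-s)F_J,&r\ge r_*.\end{cases}$$
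The two formulas agree near $r_*$, so $u_k\in C_c^\infty$.

Since $f$ is real, $(H-k^2)u_k$ equals $\cos(\Theta(k)-ks)f$ plus the real parts of unimodular multiples of the residuals above. Let $\mathcal E(k)$ be the sum of the seminorms of these residuals. By (1),
$$|\cos(\Theta(k)-ks)|\,[f]_k\le\sqrt\eta\,\|u_k\|+\mathcal E(k). \tag{12}$$

For a fixed shell, the intervals of $k$ used in Lemmas 2 and 3 are disjoint, so their lengths add up to at most $|I|$. Summing over the shells with Minkowski's inequality and (10) gives
$$\|\mathcal E\|_{L^2(\mathcal G)}\le C_I\delta+o(1)+O\Big(\sum_n\lambda_n^{-2}+L^{-3/2}\Big)=C_I\delta+o(1).$$

For fixed $k$, the set of $s\in[0,1]$ with $|\cos(\Theta(k)-ks)|<\sqrt\delta$ has measure at most $C_I\sqrt\delta$. By Fubini's theorem, we can choose $s$ so that this inequality holds only on a set of $k$ of measure at most $C_I\sqrt\delta$. On the rest of $\mathcal G$, (12) gives
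$$[f]_k\le\delta^{-1/2}\big(\sqrt\eta\,\|u_k\|+\mathcal E(k)\big).$$
Integrate and let $\eta\to0$. The resulting bound for $\int_I\min(1,[f]_k)\,dk$ is $C_I\sqrt\delta+o(1)$. This proves Proposition 1, and with it Theorem A. ∎

## 8. Proof of Theorem B

The notation of this section is independent of Sections 3–7.

We find $c=c(d)\in(0,1/4)$ such that $A\le c$ implies that $H=H_V$ is purely a.c. on $(1,4)$. This suffices. Indeed, replacing $V$ by $\mu^{-2}V(\cdot/\mu)$ divides energies by $\mu^2$ and divides $A$ by $\mu$. The theorem then follows with $C_d=c^{-2}$.

We use Kato's theorem [10] that $H$ has no eigenvalue larger than $A^2$.

Take real $f\in C_c^\infty(\mathbb R^d)$ and real $\phi\in C_c^\infty((1,4))$. Set
$$u(t)=\cos(t\sqrt H)\,\phi(H)f,\qquad\text{so that}\qquad u_{tt}-\Delta u+Vu=0.$$
It suffices to show that the spectral measure of $\phi(H)f$ is absolutely continuous.

We can write $u(t)=G_t\big((H+\|V\|_\infty)^{1/2}\big)f$, where $G_t$ is even, has fixed compact support, and has $C^j$ norm $O(\langle t\rangle^j)$. Fourier inversion and finite propagation speed give
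$$\|\langle x\rangle^N\partial_t^ju(t)\|\le C_{N,j}\langle t\rangle^{N+2}.$$
By the equation, the same bound holds in $H^2$. This justifies the integrations by parts below.

From now on, constants $C$ depend only on $d$. Constants $C_*$ may depend on all the data, but not on the regularization parameter $\eta$ introduced in Step 2.

### Step 1. A weighted energy inequality

Put $r=|x|$, $s=t+c^{-1}$ and $D=t-r$. Define the following functions of $D$:
$$\rho=(D^2+c^{-2})^{1/2},\qquad w=(\rho+D)^{-1/4},\qquad a=\rho w .$$
They satisfy
$$w'=-\frac{w}{4\rho},\qquad -\tfrac54w\le a'\le\tfrac34w,\qquad a(D+\tau)\le C\langle\tau\rangle^3a(D). \tag{13}$$
For $t\ge0$ we also have $\rho+r\ge s/2$.

Write
$$Lu=u_t+u_r,\qquad Pu=rLu+\tfrac{d-1}2u,\qquad e=u_t^2+|\nabla u|^2,\qquad g=e+2u_tu_r .$$
Note that $(Lu)^2\le g\le2e$. Direct differentiation gives
$$2(u_{tt}-\Delta u)Pu=\partial_t\big[rg+(d-1)uu_t\big]-\operatorname{div}\big[2Pu\,\nabla u+x(u_t^2-|\nabla u|^2)\big]+g .$$
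The first bracket plus the radial component of the second equals $2Lu\,Pu$. Therefore
$$\frac{d}{dt}\int w\big(rg+(d-1)uu_t\big)dx=\int\big(2w'Lu\,Pu-wg-2wVu\,Pu\big)dx .$$
The usual energy identity gives
$$\frac d{dt}\int a(e+Vu^2)\,dx=\int a'(g+Vu^2)\,dx .$$

Let $\mathcal E(t)$ be the sum of the two integrals being differentiated. Put
$$\mathcal P=\int(ae+wrg)\,dx,\qquad \mathcal U=\int au^2dx,\qquad \mathcal R=\int a\,(r^2V^2+|V|+c^2)\,u^2dx .$$
All these quantities are at most $C_*\langle t\rangle^8$ in absolute value. Since $\rho^{-1}\le c$, the Cauchy–Schwarz inequality gives
$$\mathcal E\ge\tfrac12\mathcal P-C\mathcal R. \tag{14}$$

For $t\ge0$, (13) gives
$$\mathcal E'\le\int w\Big(-\frac{s}{8\rho}(Lu)^2+C(r|V|+\rho^{-1})|u||Lu|+C|V|u^2\Big)dx .$$
Complete the square in $|Lu|$, and use $1\le2(\rho+r)/s$ in the last term. The result is
$$\mathcal E'\le C\mathcal R/s. \tag{15}$$
No derivative of $V$ has been used.

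### Step 2. Absorbing the remainder

For $0<\eta\le1$ and $t\ge0$, put
$$\Omega=s^{-1/8}(1+\eta s)^{-10},\qquad \omega=\Omega/s .$$
Then $\omega/8\le-\Omega'\le11\omega$. Multiply (15) by $\Omega$, integrate by parts, and use (14). This gives
$$\int_0^\infty\omega\mathcal P\,dt\le C_*+C\int_0^\infty\omega\mathcal R\,dt. \tag{16}$$

The time frequencies of $u$ lie in $\pm[1,2]$. Hence $u$ is the time convolution of $u_t$ with a fixed Schwartz function. By (13), $\mathcal U$ is bounded by the convolution of $\mathcal P$ with a fixed rapidly decreasing function.

We have $\omega(t)\le C\langle t-t'\rangle^{12}\omega(t')$ for $t,t'\ge0$. Negative times $t'$ contribute at most $C_*$. Thus
$$\int_0^\infty\omega\,\mathcal U\,dt\le C_*+C\int_0^\infty\omega\mathcal P\,dt. \tag{17}$$

Since $A\le c$, there are a ball $B$ and a constant $C_V$ such that
$$\mathcal R\le3c^2\,\mathcal U+C_V\int_Bau^2dx. \tag{18}$$
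We claim that, for every $\varepsilon>0$,
$$\int_0^\infty\omega\int_Bau^2\,dx\,dt\le C\varepsilon\int_0^\infty\omega(\mathcal U+\mathcal P)\,dt+C_*(\varepsilon). \tag{19}$$

To prove this, first note that there are a ball $B'\supset B$ and a constant $C'$ such that
$$\|v\|_{L^2(B)}^2\le\varepsilon\|v\|^2_{L^2(B')}+C'\|(H-k^2)v\|^2_{L^2(B')}\qquad(v\in H^2,\ \tfrac12\le|k|\le3). \tag{20}$$
Otherwise, take counterexamples normalized in $L^2(B)$, with $C'$ and the radius of $B'$ tending to infinity. Interior elliptic estimates and Rellich's theorem produce a nonzero $L^2$ eigenfunction with eigenvalue at least $1/4>A^2$. This contradicts Kato's theorem.

Fix a real Schwartz function $b$ with $\int b^2=1$ and $\operatorname{supp}\hat b\subset[-\frac12,\frac12]$. For $T\ge1$ let $b_T=T^{-1/2}b(\cdot/T)$. Apply (20) to the time Fourier transform of $b_T(t-\tau)u(t)$. Since $(\partial_t^2+H)(b_Tu)=2b_T'u_t+b_T''u$, Plancherel's theorem gives, for a sufficiently large fixed $T$,
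$$\int b_T^2(t-\tau)\|u\|_{L^2(B)}^2dt\le\varepsilon\int\tilde b_T(t-\tau)\big(\|u\|^2_{L^2(B')}+\|u_t\|^2_{L^2(B')}\big)dt .$$
Here $\tilde b_T=T^{-1}\big(b^2+(b')^2+(b'')^2\big)(\cdot/T)$.

Multiply by $\omega(\tau)a(\tau)$ and integrate over $\tau\ge0$. The logarithmic derivative of this weight is $O(1/(1+\tau))$, uniformly in $\eta$. So there is $t_1$, independent of $\eta$, such that for $t\ge t_1$:

- its convolutions with $b_T^2$ and $\tilde b_T$ are comparable to $\omega(t)a(t)$, with absolute constants;
- $a(t-r)$ and $a(t)$ differ by at most a factor $2$ on $B'$.

The times $t<t_1$ contribute at most $C_*(\varepsilon)$. This proves (19).

Insert (17)–(19) into (16). Choose first $c=c(d)$ and then $\varepsilon$ small enough to absorb $\int\omega\mathcal P$, which is finite for $\eta>0$. Letting $\eta\to0$, we obtain
$$\int_0^\infty s^{-9/8}(\mathcal P+\mathcal U)\,dt<\infty. \tag{21}$$

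### Step 3. The Fourier transform of the spectral measure

Put
$$m(\tau)=-\big\langle\sqrt H\sin(\tau\sqrt H)\,\phi(H)f,\ \phi(H)f\big\rangle .$$
The addition formula for the sine and a radial integration by parts give
$$\begin{aligned}m(t+t')&=\langle u_t(t),u(t')\rangle+\langle u(t),u_t(t')\rangle\\&=\langle Lu(t),u(t')\rangle+\langle u(t),Lu(t')\rangle+(d-1)\langle u(t),r^{-1}u(t')\rangle .\end{aligned} \tag{22}$$

Now let $T$ be large. Implied constants below are independent of $T$. By (21), there is a set $G\subset[T,4T]$, whose complement in $[T,4T]$ has measure at most $T/4$, on which
$$\mathcal P+\mathcal U\lesssim T^{1/8}.$$

For $t\in G$ we have $a+wr\ge ws/2\gtrsim T^{3/4}$ everywhere, and $a\gtrsim T^{3/4}$ for $r\le T/2$. Since $d\ge2$, the weight $1/r$ is locally form bounded on $H^1$. Consequently,
$$\|Lu(t)\|^2\lesssim T^{-5/8},\qquad \int\frac{u^2}{r}\,dx\lesssim\frac1T+\int_{r\le T/2}(u^2+|\nabla u|^2)\,dx\lesssim T^{-5/8}.$$

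We also have $\int_T^{4T}a(t'-r)^{-1}dt'\lesssim T^{1/4}$, uniformly in $r$. Hence
$$\iint_{G\times G}|\langle Lu(t),u(t')\rangle|^2dt\,dt'\le\iint_{G\times G}\mathcal U(t')\int\frac{(Lu(t))^2}{a(t'-r)}\,dx\,dt\,dt'\lesssim T^{\frac18+\frac14+1-\frac58}=T^{3/4}.$$
The second term of (22) satisfies the same bound by symmetry. The third contributes $O(T^{2-5/4})=O(T^{3/4})$.

For each $\tau\in[3T,6T]$, the set of $t$ with $t\in G$ and $\tau-t\in G$ has measure at least $T/2$. Therefore
$$\int_{3T}^{6T}|m(\tau)|^2d\tau\le\frac2T\iint_{G\times G}|m(t+t')|^2dt\,dt'\lesssim T^{-1/4}.$$
Summing over dyadic $T$ shows that the odd function $m$ belongs to $L^2(\mathbb R)$.

Up to a constant, $m$ is the Fourier transform of the odd extension of the measure $k\,d\mu_{\phi(H)f}(k^2)$. By Plancherel's theorem, this measure is absolutely continuous. This proves Theorem B. ∎
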